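\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}

\renewcommand{\o}{{\mathcal O}}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\bir}{\operatorname{Bir}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\psaut}{\operatorname{PsAut}}
\newcommand{\pic}{\operatorname{Pic}}
\newcommand{\cl}{\operatorname{Cl}}
\newcommand{\ns}{\operatorname{NS}}
\newcommand{\alb}{\operatorname{Alb}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\val}{\operatorname{Val}}

\begin{document}

\title{Birational automorphisms without minimal models}
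\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Let $X$ be a variety over an algebraically closed field $k$ and
$\bir(X)$ the group of its birational self-maps. A group is called
{\it Jordan} if there is a constant $J$ such that each of its finite
subgroups has a normal abelian subgroup of index $\leq J$.
This property fails for $\bir(C\times \p^1)$ when $C$ is an elliptic
curve \cite{zar}, and in characteristic $p$ it fails already for
$\bir(\p^1)$. Both varieties are covered by rational curves.
In characteristic 0 there are no other kinds of examples.

\begin{thm}\cite{han, pro-shr}\label{char0.thm}
Let $X$ be a non-uniruled variety over an algebraically closed field of
characteristic $0$. Then $\bir(X)$ is an extension of a countable group
by an abelian variety, and it is Jordan.
\end{thm}

The Jordan property is proved in \cite{pro-shr} by running the minimal
model program until no more divisors get contracted. On the resulting
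variety every birational self-map is an isomorphism in codimension 1,
so $\bir(X)$ acts on its N\'eron--Severi group.

Chen and Shramov asked whether the Jordan property for non-uniruled
varieties persists in characteristic $p$ \cite[Question 14.1]{che-shr}.
They proved it for surfaces. In higher dimensions they proved it for the
group of biregular automorphisms of a smooth projective variety of
nonnegative Kodaira dimension. See \cite{hu} for general projective
varieties and \cite{lmz} for a survey. For birational maps, the method of
\cite{pro-shr} needs contractions and flips, and these are not available
in characteristic $p$ in arbitrary dimension.

We answer the question for smooth projective varieties of every
dimension and characteristic. The hypothesis we need is that $K_X$ be
pseudo-effective. It holds if $X$ is not uniruled (\ref{psef.say}). It
also holds if $\kappa(X)\geq 0$, and in characteristic $p$ such a variety
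can be unirational.

\begin{thm}\label{main.thm}
Let $X$ be a smooth projective variety over an algebraically closed field
$k$ of any characteristic, with $K_X$ pseudo-effective. Then there is an
abelian variety $B$, acting faithfully on a projective variety birational
to $X$, and a homomorphism $\rho:\bir(X)\to \GL_N(\z)$ such that
\begin{enumerate}
\item $B(k)$ is a normal subgroup of $\bir(X)$,
\item $B(k)$ is a subgroup of finite index in $\ker\rho$, and
\item $B$ acts on the Albanese variety of $X$ by translations, through a
homomorphism $\tau:B\to\alb(X)$ with finite kernel.
\end{enumerate}
In particular, $\bir(X)$ is Jordan.
\end{thm}

The question in \cite{che-shr} allows singular varieties, and for these
(\ref{main.thm}) applies only once a smooth projective model is known.
Such models exist in dimension $\leq 3$ for every $p$ \cite{cos-pil}.
Resolution in dimension $n$, for $p$ large compared to $n$, is announced
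in \cite{per-sch}. We do not prove the Jordan property for a variety that
has no resolution.

Among the consequences of (\ref{main.thm}) are the boundedness of finite
subgroups over finitely generated fields (\ref{jordan.cor}), the Tits
alternative (\ref{tits.cor}) and the algebraicity of first dynamical
degrees (\ref{dyn.cor}).

In the proof, the divisors that the minimal model program should contract
are deleted instead. We show that only finitely many divisors of $X$ are
contracted by elements of $\bir(X)$, and that on their complement $U$
every divisor still has a finite dimensional space of sections
(\ref{U.prop}). These are forms of the birational invariance and the
rigidity of Nakayama's negative part $N_\sigma(K_X)$
\cite[Chap.III]{nak}; we prove them directly.

The second step is a structure theorem for the pseudo-automorphisms of
any normal variety with this finiteness property (\ref{psaut.thm}).
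For projective varieties, the action of pseudo-automorphisms on divisor
classes is used in \cite{pro-shr, can-cor, lmz}. The new point is that $U$
need be neither projective nor complete. As a by-product, Hu's theorem on
automorphism groups of projective varieties extends to all complete
varieties (\ref{complete.cor}).

The ground field is algebraically closed, except in (\ref{jordan.cor}).
Varieties are integral and separated. Algebraic groups are reduced and of
finite type, but need not be affine or connected. The classical results
that we use are recalled at the end.

\subsection*{Contracted divisors}

{\ }\medskip

\begin{defn}\label{psaut.defn}
Let $U$ be a normal variety. A prime divisor $D\subset U$ gives a
valuation $v_D$ of $k(U)$. Let $\val(U)$ be the set of these valuations.
The group $\bir(U)$ acts on the set of all valuations of $k(U)$.
An element $g\in\bir(U)$ is a {\it pseudo-automorphism} if it maps
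$\val(U)$ onto itself. Equivalently, $g$ restricts to an isomorphism
$U_1\to U_2$ between open subsets of $U$ whose complements have
codimension $\geq 2$. Pseudo-automorphisms form a group $\psaut(U)$, which
acts on Weil divisors and on the class group $\cl(U)$.

We call $U$ {\it almost complete} if $H^0\bigl(U,\o_U(D)\bigr)$ is finite
dimensional for every Weil divisor $D$ on $U$.

Both notions depend only on the field $k(U)$ and on the set $\val(U)$.
\end{defn}

\begin{say}[Notation]\label{notation.say}
For the rest of this section, $X$ is a smooth projective variety of
dimension $n$ and $H$ is an effective, very ample divisor on it.
Thus $K_X$ is pseudo-effective iff, for every rational $\epsilon>0$, there
is an effective $\q$-divisor $\Delta\sim_{\q}K_X+\epsilon H$.

Let $v$ be a divisorial valuation of $k(X)$ and $L$ a divisor on $X$.
We write $v(L)$ for the value of $v$ on a local equation of $L$ at the
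center of $v$. This extends linearly to $\q$-divisors, and $v(L)\geq 0$
if $L$ is effective.

Let $g:X\dashrightarrow X'$ be a birational map to a smooth projective
variety. It is defined at the generic point of every prime divisor
$D\subset X$. We say that $g$ {\it contracts} $D$ if the image of this
point has codimension $\geq 2$. After identifying the function fields,
this holds iff $v_D\notin\val(X')$.
\end{say}

\begin{lem}\label{contr.lem}
Assume that $g:X\dashrightarrow X'$ as above contracts $D$. Then there is
a constant $C$ such that, for every rational $\epsilon>0$ and every
effective $\q$-divisor $\Delta\sim_{\q}K_X+\epsilon H$,
$$
\mult_D\Delta\geq 1-C\epsilon.
$$
\end{lem}

Proof. Identify $k(X)$ with $k(X')$ and fix a nonzero rational $n$-form.
Let $K_X$ and $K_{X'}$ be its divisors on $X$ and on $X'$.
A regular $n$-form pulls back to a regular $n$-form, so
$$
\mult_PK_{X'}\geq v_P(K_X)
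\quad\mbox{for every prime divisor $P\subset X'$.}
\eqno{(\ref{contr.lem}.1)}
$$
The map $g$ is not quasi-finite at the generic point of $D$, hence not
\'etale there. Thus its Jacobian vanishes along $D$, that is,
$$
\mult_DK_X\geq v_D(K_{X'})+1.
\eqno{(\ref{contr.lem}.2)}
$$

Set $H':=\sum_P v_P(H)\cdot P$, where $P$ runs through the prime divisors
of $X'$. The sum is finite since $g$ is an isomorphism between dense open
sets. Write
$$
\Delta=K_X+\epsilon H+\tfrac1m\ddiv_X(f)
\quad\mbox{and set}\quad
\Delta':=K_{X'}+\epsilon H'+\tfrac1m\ddiv_{X'}(f).
$$
By (\ref{contr.lem}.1), $\mult_P\Delta'\geq v_P(\Delta)\geq 0$ for every
$P$, so $\Delta'$ is effective. Using (\ref{contr.lem}.2) we get
$$
\begin{array}{rcl}
0\leq v_D(\Delta')&=& v_D(K_{X'})+\epsilon\, v_D(H')+\tfrac1m v_D(f)\\[3pt]
&\leq& \mult_D\Delta-1+\epsilon\bigl(v_D(H')-\mult_DH\bigr).
\end{array}
$$
Thus $C:=v_D(H')$ works. \qed

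\begin{lem}\label{finite.lem}
If $K_X$ is pseudo-effective, then only finitely many prime divisors of $X$
are contracted by some element of $\bir(X)$. The sum of their degrees is
at most $K_X\cdot H^{n-1}$.
\end{lem}

Proof. Let $D_1,\dots,D_r$ be distinct prime divisors, each contracted by
some element of $\bir(X)$. By (\ref{contr.lem}) there is a $C$ such that
$\Delta\geq (1-C\epsilon)\sum D_i$ for every effective
$\Delta\sim_{\q}K_X+\epsilon H$. Such a $\Delta$ exists for every rational
$\epsilon>0$. Intersecting with $H^{n-1}$ and letting $\epsilon\to 0$ gives
$r\leq \sum D_i\cdot H^{n-1}\leq K_X\cdot H^{n-1}$. \qed
\medskip

Different $D_i$ may be contracted by different maps, and we do not have a
variety on which all of them are contracted. The next estimate serves
instead.

\begin{lem}\label{pole.lem}
Assume that $K_X$ is pseudo-effective and let $D_1,\dots,D_r$ be all the
divisors in (\ref{finite.lem}). There is a constant $c\geq 0$ with the
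following property. Let $L$ be a divisor on $X$ and $m>0$, $a_1,\dots,a_r$
integers such that
\begin{enumerate}
\item $mH-L$ is ample, and
\item $L+\sum a_iD_i$ is linearly equivalent to an effective divisor $M$
that contains none of the $D_i$.
\end{enumerate}
Then $a_i\leq cm$ for every $i$.
\end{lem}

Proof. We may assume that $r>0$. By (\ref{contr.lem}) we can fix a
rational $\epsilon>0$ such that
$$
\mbox{every effective $\q$-divisor $\sim_{\q}K_X+2\epsilon H$ contains
all the $D_i$.}
\eqno{(\ref{pole.lem}.3)}
$$
Fix also an effective $\Delta\sim_{\q}K_X+\epsilon H$. Set
$b:=\max_i\mult_{D_i}\Delta$ and $c:=b/\epsilon$.

Given $L,m,a_i,M$, we may assume that $a:=\max_i a_i$ is positive. Choose
an effective $\q$-divisor $R\sim_{\q}mH-L$ that contains none of the
$D_i$, and set
$$
t:=\min\bigl\{ (\mult_{D_i}\Delta)/a_i \ :\  a_i>0\bigr\}\leq b/a.
$$
By the choice of $t$, the $\q$-divisor
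$$
\Delta_1:=\Delta-t\textstyle{\sum} a_iD_i+t(M+R)
\ \sim_{\q}\ K_X+(\epsilon+tm)H
$$
is effective, and at least one of the $D_i$ does not appear in it.
If $tm\leq\epsilon$, then adding $(\epsilon-tm)$ times a general member of
$|H|$ to $\Delta_1$ contradicts (\ref{pole.lem}.3). Therefore
$\epsilon<tm\leq bm/a$, and so $a<cm$. \qed

\begin{prop}\label{U.prop}
Let $X$ be a smooth projective variety with $K_X$ pseudo-effective. Let
$E=\sum D_i$ be the sum of the prime divisors that are contracted by some
element of $\bir(X)$, and set $U:=X\setminus E$. Then
\begin{enumerate}
\item $\bir(X)=\psaut(U)$, and
\item $U$ is almost complete.
\end{enumerate}
\end{prop}

Proof. By (\ref{finite.lem}), $U$ is open. A valuation lies in $\val(U)$
iff its whole $\bir(X)$-orbit lies in $\val(X)$. Thus $\val(U)$ is
$\bir(X)$-invariant, which is (1).

Every Weil divisor on $U$ is the restriction of a divisor $L$ on $X$.
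Choose $m>0$ such that $mH-L$ is ample. If
$0\neq f\in H^0\bigl(U,\o_U(L)\bigr)$ then
$$
\ddiv_X(f)+L=M-\textstyle{\sum} a_iD_i,
$$
where $M$ is effective and contains none of the $D_i$. By
(\ref{pole.lem}), $a_i\leq cm$. Hence $H^0\bigl(U,\o_U(L)\bigr)$ is
contained in $H^0\bigl(X,\o_X(L+\lceil cm\rceil E)\bigr)$, which is finite
dimensional. \qed

\subsection*{Almost complete varieties}

{\ }\medskip

The canonical class plays no role in the next theorem, and no resolution
of singularities is needed for it.

\begin{thm}\label{psaut.thm}
Let $U$ be a normal, almost complete variety. Then there is a homomorphism
$\rho:\psaut(U)\to\GL_N(\z)$, a projective variety $Y$ birational to $U$,
and an algebraic group $G$ acting faithfully on $Y$ such that
$\ker\rho\subset G(k)$.
\end{thm}

Proof. We first define $\rho$. The elements of its kernel move an ample
class only by line bundles that come from the Albanese variety. The
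sections of all these twists generate a coherent sheaf on the Albanese
variety, and $Y$ is found inside its projectivization.
\medskip

\ref{psaut.thm}.1 {\it The homomorphism $\rho$.}

Let $a:U\dashrightarrow A$ be the Albanese map (\ref{alb.say}). Cover $U$
by finitely many affine open sets $V_j$ and choose projective closures
$\bar V_j$. Let $X$ be the normalization of the closure of the image of the
diagonal rational map $U\dashrightarrow A\times\prod_j\bar V_j$. Then $X$
is a normal projective variety and $a:X\to A$ is a morphism. Each
$X\to\bar V_j$ is an isomorphism over the codimension 1 points of $V_j$,
so $\val(U)\subset\val(X)$. The complement of $\val(U)$ consists of
finitely many prime divisors $D_1,\dots,D_r$. Set $E:=\sum D_i$. By
(\ref{psaut.defn}) we may replace $U$ by $X\setminus E$.

Every $g\in\psaut(U)$ induces an automorphism $g_A$ of the variety $A$
such that $a\circ g=g_A\circ a$. Hence $\psaut(U)$ acts on
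$$
\Lambda:=\bigl(\cl(U)/a^*\pic^0(A)\bigr)\oplus\ns(A).
$$
Since $\cl(U)$ is a quotient of $\cl(X)$, the group $\Lambda$ is finitely
generated by (\ref{alb.say}). By (\ref{lattice.say}), $\aut(\Lambda)$
embeds into some $\GL_N(\z)$. This defines $\rho$. Its kernel $\Gamma$
consists of the pseudo-automorphisms that act trivially on $\Lambda$.
\medskip

\ref{psaut.thm}.2 {\it A coherent sheaf on $A$.}

Let $H$ be a very ample line bundle on $X$ and consider the quasi coherent
sheaf
$$
Q:=(a|_U)_*\bigl(H|_U\bigr).
$$
Let $F\subset Q$ be the sum of the images of all homomorphisms
$\alpha\to Q$, where $\alpha$ runs through the line bundles in
$\pic^0(A)$. (Generating a sheaf in this way is the idea behind continuous
global generation \cite{par-pop}.) We claim that $F$ is coherent.

Let $\Theta$ be the square of an ample line bundle on $A$. Then
$\Theta\otimes\alpha$ is generated by global sections for every
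$\alpha\in\pic^0(A)$. Since $H^0(U,H\otimes a^*\Theta)$ is finite
dimensional, there is an integer $e$ such that its elements have poles of
order $\leq e$ along every $D_i$.

A homomorphism $\alpha\to Q$ is the same as a section
$s\in H^0(U,H\otimes a^*\alpha^{-1})$. Choose
$\theta\in H^0(A,\Theta\otimes\alpha)$ that does not vanish identically on
any $a(D_i)$. Then $s\cdot a^*\theta\in H^0(U,H\otimes a^*\Theta)$ has the
same order as $s$ along each $D_i$. Thus $s$ has poles of order $\leq e$,
independently of $\alpha$. This shows that
$$
F\subset a_*\bigl(H\otimes\o_X(eE)\bigr).
$$
The right hand side is coherent, and hence so is $F$.
\medskip

\ref{psaut.thm}.3 {\it The variety $Y$.}

Taking $\alpha=\o_A$ shows that $H^0(X,H)\subset H^0(A,F)$. Therefore the
evaluation map $(a|_U)^*F\to H|_U$ is surjective and defines an
$A$-morphism
$$
\iota:U\to \p_A(F):=\operatorname{Proj}_A\operatorname{Sym}F.
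$$
Let $Y$ be the closure of its image, $\pi:Y\to A$ the projection and
$\o_Y(1)$ the tautological line bundle, which is $\pi$-ample. The subfield
$k(Y)\subset k(U)$ contains the ratios of the sections in $H^0(X,H)$.
Since $H$ is very ample, $\iota:U\to Y$ is birational.

Let $g\in\Gamma$, and let $g:U_1\to U_2$ be an isomorphism as in
(\ref{psaut.defn}). Since $g$ fixes the class of $H$ in $\Lambda$, there is
a $\beta\in\pic^0(A)$ and an isomorphism
$$
g^*\bigl(H|_{U_2}\bigr)\cong (H\otimes a^*\beta)|_{U_1}.
$$
As $U$ is normal, $Q=(a|_{U_i})_*(H|_{U_i})$ for $i=1,2$. Thus pulling back
sections by $g$ gives an isomorphism $g_A^*Q\cong Q\otimes\beta$, which
commutes with the evaluation maps on $U_1$. Both $g_A^*$ and
$\otimes\beta$ permute $\pic^0(A)$. So, by the definition of $F$, this
isomorphism restricts to
$$
g_A^*F\cong F\otimes\beta.
$$
We obtain an automorphism
$$
\tilde g:\p_A(F)=\p_A(F\otimes\beta)\cong\p_A(g_A^*F)\to\p_A(F),
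$$
lying over $g_A$, such that $\tilde g\circ\iota=\iota\circ g$ on $U_1$.
In particular $\tilde g$ maps $Y$ onto itself. That is, $g$ acts on $Y$ as
a biregular automorphism, and
$$
g^*\o_Y(1)\cong\o_Y(1)\otimes\pi^*\beta.
\eqno{(\ref{psaut.thm}.4)}
$$
\medskip

\ref{psaut.thm}.5 {\it The group $G$.}

Choose $m$ such that $L:=\o_Y(1)\otimes\pi^*\Theta^{m}$ is ample, and let
$g\in\Gamma$. Since $g_A$ acts trivially on $\ns(A)$, it follows from
(\ref{psaut.thm}.4) that $g^*L\otimes L^{-1}\in\pi^*\pic^0(A)$. Euler
characteristics are constant in connected families, so the Hilbert
polynomial of the graph of $g$ in $(Y\times Y, L\boxtimes L)$ is
$$
\chi\bigl(Y,(L\otimes g^*L)^{t}\bigr)=\chi\bigl(Y,L^{2t}\bigr),
$$
which does not depend on $g$. The automorphism group scheme of $Y$ is an
open subscheme of the Hilbert scheme of $Y\times Y$, and the part with a
given Hilbert polynomial is of finite type \cite{fga}. Hence $\Gamma$ meets
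only finitely many connected components of the automorphism group scheme.
Their union, with the reduced structure, is the required algebraic group
$G$. \qed

\begin{say}[Proof of (\ref{main.thm})]\label{main.proof}
By (\ref{U.prop}), $\bir(X)=\psaut(U)$ for an almost complete open set
$U\subset X$. Let $\rho$, $\Gamma=\ker\rho$, $\pi:Y\to A=\alb(X)$ and $G$
be as in the proof of (\ref{psaut.thm}). Then
$$
\Gamma\subset G(k)\subset\bir(Y)=\bir(X).
$$
Let $B$ be the identity component of $G$.

If $B$ is not an abelian variety then, by Chevalley's theorem, it contains
a connected affine algebraic group of positive dimension, hence a copy of
${\mathbb G}_a$ or ${\mathbb G}_m$. This subgroup acts nontrivially on $Y$,
which is impossible by (\ref{ruled.say}). So $B$ is an abelian variety.

Since $B(k)$ is divisible, it has no nontrivial finite quotients. The group
$\GL_N(\z)$ is residually finite, thus $B(k)\subset\Gamma$. The index is at
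most the number of components of $G$, which gives (2). Moreover, $B(k)$ is
the smallest subgroup of finite index in $\Gamma$. It is therefore
characteristic in $\Gamma$ and normal in $\bir(X)$, proving (1).

Part (3) is a case of the Nishi--Matsumura theorem \cite{mat}, and here it
can be seen directly. The morphism $B\times Y\to A$ given by
$(b,y)\mapsto\pi(by)-\pi(y)$ vanishes on $\{0\}\times Y$. By the rigidity
lemma it does not depend on $y$, so it comes from a homomorphism
$\tau:B\to A$. Let $B_1$ be the reduced identity component of $\ker\tau$.
For $y\in Y$, the orbit map $o_y:B_1\to Y$ lands in a fiber of $\pi$. By
(\ref{psaut.thm}.4), $o_y^*\o_Y(1)$ is invariant under all translations of
$B_1$, hence numerically trivial. As $\o_Y(1)$ is ample on the fibers of
$\pi$, the map $o_y$ is constant. Thus $B_1$ acts trivially on $Y$ and
$B_1=0$.

Finally let $W\subset\bir(X)$ be a finite subgroup. Then $W\cap B(k)$ is a
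normal abelian subgroup of $W$ and, by (\ref{lattice.say}),
$$
\bigl[W:W\cap B(k)\bigr]\leq
\bigl|\GL_N(\z/3)\bigr|\cdot\bigl[\Gamma:B(k)\bigr].
\eqno{(\ref{main.proof}.1)}
$$
The right hand side depends only on $X$. \qed
\end{say}

\subsection*{Applications}

{\ }\medskip

Following \cite{hu}, a group is called {\it $p$-Jordan} if there are
constants $J,e$ such that every finite subgroup $W$ has a normal abelian
subgroup of order prime to $p$ and of index $\leq J\cdot|W_p|^e$. Here
$W_p$ is a Sylow $p$-subgroup of $W$.

\begin{cor}\label{jordan.cor}
Let $k$ be any field and $X$ a geometrically integral $k$-variety. Assume
that $X_{\bar k}$ is birational to a smooth projective variety whose
canonical class is pseudo-effective. (For instance, $X_{\bar k}$ can be any
non-uniruled variety of dimension $\leq 3$.) Then
\begin{enumerate}
\item $\bir(X)$ is Jordan, and it is $p$-Jordan if $k$ has characteristic
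$p>0$.
\item If $\alb(X_{\bar k})=0$, or if $k$ is finitely generated over its
prime field, then the finite subgroups of $\bir(X)$ have bounded order.
\end{enumerate}
\end{cor}

Proof. We have $\bir(X)\subset\bir(X_{\bar k})$, and (\ref{main.thm})
applies to the larger group. Let $W\subset\bir(X)$ be finite and set
$W_0:=W\cap B(\bar k)$. By (\ref{main.proof}.1), the subgroup $W_0$ and its
prime to $p$ part give (1).

For (2) we need to bound $|W_0|$. If $A:=\alb(X_{\bar k})$ is zero then
$B=0$. Assume next that $k$ is finitely generated. Choose a finite
extension $k'/k$ over which $A$ and the Albanese map $a$ are defined. If
$g\in W_0$, then the rational map $a\circ g-a$ is defined over $k'$ and has
constant value $\tau(g)$. Thus $\tau(W_0)$ lies in the torsion subgroup of
$A(k')$, which is finite since $A(k')$ is finitely generated
\cite{lan-ner}. The kernel of $\tau$ is finite as well. \qed

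\begin{cor}\label{tits.cor}
Let $X$ be as in (\ref{main.thm}). Then every subgroup $S\subset\bir(X)$
contains either a nonabelian free group or a solvable subgroup of finite
index.
\end{cor}

Proof. The alternative holds for $\rho(S)$ by \cite{tits}, and a free
subgroup of $\rho(S)$ lifts to $S$. So we may assume that $\rho(S)$ is
solvable. Then $S/\bigl(S\cap B(k)\bigr)$ has a finite normal subgroup with
solvable quotient. The centralizer of this finite subgroup is solvable and
has finite index, and the same holds for its preimage in $S$. \qed
\medskip

Let $X$ and $H$ be as in (\ref{notation.say}). The {\it degree} of
$g\in\bir(X)$ is $\deg g:=M\cdot H^{n-1}$, where $M$ is the birational
transform under $g^{-1}$ of a general member of $|H|$. The {\it first
dynamical degree} is $\lambda_1(g):=\lim_j(\deg g^j)^{1/j}$. For birational
self-maps of projective spaces it can be transcendental \cite{bdjk}.

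\begin{cor}\label{dyn.cor}
Let $X$ be as in (\ref{main.thm}). Then $\lambda_1(g)$ is an algebraic
integer for every $g\in\bir(X)$.
\end{cor}

Proof. Let $U=X\setminus\sum D_i$ be as in (\ref{U.prop}). By
(\ref{psaut.thm}.1), $g^*$ acts through an integer matrix $T$ on
$$
V:=\bigl(\cl(U)/a^*\pic^0(A)\bigr)\otimes\rr=
\ns(X)_{\rr}/\langle D_1,\dots,D_r\rangle.
$$
Fix a norm on $\ns(X)_{\rr}$ and give $V$ the quotient norm. Let $h\in V$
be the class of $H$, and let $M_j$ be the divisor that computes
$\deg g^j$. It contains none of the $D_i$, and its class in $V$ is $T^jh$.
Below, $C_1,C_2,\dots$ are constants that do not depend on $j$.

The norm of an effective class is bounded by a fixed multiple of its
degree, so $\|T^jh\|\leq C_1\deg g^j$. Conversely, there are integers $a_i$
such that $L:=M_j-\sum a_iD_i$ has norm $\leq\|T^jh\|+C_2$. Then $mH-L$ is
ample for some $0<m\leq C_3(\|L\|+1)$, and $a_i\leq cm$ by
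(\ref{pole.lem}). Hence
$$
\deg g^j=\bigl(L+\textstyle{\sum}a_iD_i\bigr)\cdot H^{n-1}
\leq C_4\bigl(\|T^jh\|+1\bigr).
$$
Thus $\lambda_1(g)$ is either $1$ or the absolute value of an eigenvalue of
$T$. \qed
\medskip

The last application uses only (\ref{psaut.thm}), so it needs no assumption
on the singularities. The projective case is in \cite{hu}. Over
${\mathbb C}$, the Jordan property of $\aut(Z)$ for complete $Z$ follows
from \cite{mpz}.

\begin{cor}\label{complete.cor}
Let $Z$ be a complete variety over an algebraically closed field of
characteristic $p>0$. Then $\aut(Z)$ is $p$-Jordan. More generally,
$\psaut(U)$ is $p$-Jordan for every normal, almost complete variety $U$.
\end{cor}

Proof. The normalization of $Z$ is almost complete and $\aut(Z)$ acts on it
faithfully, so it is enough to prove the second claim. Take $\rho$ and $G$
as in (\ref{psaut.thm}) and set $d:=|\GL_N(\z/3)|$. Let
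$W\subset\psaut(U)$ be finite. Then $W_1:=W\cap\ker\rho$ is normal of index
$\leq d$ in $W$, and it lies in $G(k)$. Every algebraic group is $p$-Jordan
\cite[Thm.1.7]{hu}. Hence $W_1$ has a normal abelian subgroup $W_2$ of
order prime to $p$ and of index $\leq J|W_p|^e$, where $J,e$ depend only on
$G$. There are at most $d$ conjugates of $W_2$ in $W$. Their intersection
is normal in $W$ and has index $\leq d\cdot J^d|W_p|^{ed}$. \qed

\subsection*{Auxiliary results}

{\ }\medskip

\begin{say}[Non-uniruled varieties]\label{psef.say}
Let $X$ be a smooth projective variety of dimension $n$ and $H$ an ample
divisor. If $K_X$ is not pseudo-effective, then there is a family of
irreducible curves $C$ that covers a dense subset of $X$ and has
$K_X\cdot C<0$. This is the duality theorem of \cite{bdpp}; see
\cite[Thm.2.22]{ful-leh} for arbitrary characteristic. By \cite{miy-mor},
through every point of such a $C$ there is a rational curve of $H$-degree
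at most $2n(H\cdot C)/(-K_X\cdot C)$; see also \cite[Sec.II.5]{rc-book}.
Thus $X$ is uniruled.
\end{say}

\begin{say}[Ruled varieties]\label{ruled.say}
A variety with a nontrivial action of ${\mathbb G}_a$ or ${\mathbb G}_m$ is
birational to a product $Z\times\p^1$ \cite{ros, mat}.

A smooth projective variety $X$ with $K_X$ pseudo-effective is not
birational to such a product. Otherwise, after shrinking $Z$, we may assume
that $Z$ is smooth and that $\phi:Z\times\p^1\to X$ is a birational
morphism. The Jacobian of $\phi$ is not identically zero, so
$K_X\cdot C\leq -2$ for the image $C$ of a general $\{z\}\times\p^1$. The
numerical class of $C$ does not depend on $z$, and the curves $C$ cover a
dense subset of $X$. So $C$ has nonnegative intersection with every
effective divisor, hence with $K_X$, a contradiction.
\end{say}

\begin{say}[Albanese varieties]\label{alb.say}
For every variety $X$ there is an abelian variety $A=\alb(X)$ and a
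rational map $a:X\dashrightarrow A$ such that every rational map from $X$
to an abelian variety $A'$ is the composite of $a$ with a unique morphism
$A\to A'$ \cite[Chap.II]{lang}. Thus $A$ is a birational invariant and
$\bir(X)$ acts on it. If $X$ is smooth, then $a$ is a morphism.

Assume that $X$ is normal and projective and that $a$ is a morphism. Then
$a^*\pic^0(A)\subset\cl(X)$ is the group of classes that are algebraically
equivalent to 0 \cite[Chap.VI]{lang}. The quotient $\cl(X)/a^*\pic^0(A)$ is
finitely generated by the theorem of the base \cite{lan-ner}.
\end{say}

\begin{say}[Integral linear groups]\label{lattice.say}
Let $\Lambda\cong\z^s\oplus T$, where $T$ is a finite abelian group. Then
$\GL_s(\z)$ is a subgroup of finite index in $\aut(\Lambda)$. Inducing up a
nonzero faithful integral representation of this subgroup, we get an
embedding of $\aut(\Lambda)$ into some $\GL_N(\z)$.

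By Minkowski's lemma, the kernel of $\GL_N(\z)\to\GL_N(\z/3)$ is torsion
free. Hence every finite subgroup of $\GL_N(\z)$ has order at most
$|\GL_N(\z/3)|$.
\end{say}

\end{document}
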